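# Finite 2-class field towers of rank four: a disproof of Martinet's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** An imaginary quadratic field whose class group has 2-rank at least 5 has an infinite 2-class field tower. Martinet asked in 1978 whether 2-rank 4 already suffices. We show that it does not. We give two infinite families of imaginary quadratic fields of 2-rank 4 whose 2-class field towers have length at most 3. They contain $\mathbb Q(\sqrt{-5565})$ and $\mathbb Q(\sqrt{-14322})$, and they make up a positive proportion of all imaginary quadratic fields of 2-rank 4. The proof is unconditional and uses no machine computation.

## 1. Introduction

### The problem and previous results

For a number field $K$, let $K^\infty$ be its maximal everywhere unramified pro-2 extension. This is the union of the 2-class field tower of $K$. The *2-rank* of $K$ is $\dim_{\mathbb F_2}\mathrm{Cl}(K)/2\,\mathrm{Cl}(K)$.

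Let $K$ be imaginary quadratic. By the Golod–Shafarevich theorem [GS], as refined by Gaschütz and Vinberg, $K^\infty/K$ is infinite if the 2-rank is at least 5. Martinet [Ma] asked whether the same holds for 2-rank 4, that is, when exactly five primes ramify in $K$. The affirmative answer is known as Martinet's conjecture. The best previous results we know are the following.

* The tower is infinite if the class group has 4-rank at least 3 (Hajir [Ha], improving a theorem of Koch).
* The tower is infinite if exactly one of the five prime discriminants of $K$ is negative (Mouhib [Mo], improving Sueyoshi [Su]).
* With three or five negative prime discriminants, the tower is infinite in many further cases (Benjamin [Be], Sueyoshi [Su], V. Wang [Wa]). The paper [Wa] surveys the problem and records that no negative result was known.
* Boston and J. Wang [BW] gave extensive computational evidence, but no proof, that the tower of $\mathbb Q(\sqrt{-5460})$ is finite.
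* Finiteness has been proved for many fields of 2-rank 2 or 3; see for example [Bu], [Le], [No]. The recent finiteness theorems of Luo [Lu] concern $p$-towers with $p$ odd and $p$-rank 2.

To our knowledge, no imaginary quadratic field of 2-rank 4 had been proved to have a finite 2-class field tower.

### New results

Write the discriminant of $K$ as a product $D=d_0d_1d_2d_3d_4$ of prime discriminants, and let $p_i$ be the prime dividing $d_i$. Using Kronecker symbols, define a matrix $\ell=(\ell_{ij})_{0\le i,j\le4}$ over $\mathbb F_2$ by
$$\ell_{ii}=0,\qquad (-1)^{\ell_{ij}}=\left(\frac{d_j}{p_i}\right)\quad(i\ne j).$$
Up to transposition and the diagonal, this is the Rédei matrix of $K$. Put
$$
M_{\rm I}=\begin{pmatrix}0&1&1&0&0\\0&0&1&1&0\\0&0&0&1&1\\1&0&0&0&1\\1&1&0&0&0\end{pmatrix},\qquad
M_{\rm II}(\lambda,\mu)=\begin{pmatrix}0&\lambda&0&\mu&1\\1&0&1&1&1\\1&0&0&1&0\\0&1&1&0&1\\0&1&0&1&0\end{pmatrix}.
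$$

**Theorem 1.** *Let $K$ be an imaginary quadratic field with five ramified primes. Suppose that, for some ordering of its prime discriminants, one of the following holds.*

* **(I)** *All $d_i$ are negative and $\ell=M_{\rm I}$.*
* **(II)** *We have $d_0=-4$, $d_1,d_2<0$, $d_3,d_4>0$, and $\ell=M_{\rm II}(\lambda,\mu)$ with $(\lambda,\mu)\ne(0,0)$.*

*Then $K$ has 2-rank 4, and its 2-class field tower is finite, of length at most 3. Moreover, $K^\infty$ is the Hilbert 2-class field of an unramified extension of $K$ of degree at most $2^{15}$.*

**Corollary 2.** *Martinet's conjecture is false, and the bound 5 in the Golod–Shafarevich criterion for imaginary quadratic fields is best possible. More precisely:*

1. *The field $\mathbb Q(\sqrt{-14322})$ satisfies* (I), *and $\mathbb Q(\sqrt{-5565})$ satisfies* (II).
2. *Each of* (I) *and* (II) *holds for infinitely many fields.*
3. *Among imaginary quadratic fields of 2-rank 4, ordered by $|D|$, those with a finite 2-class field tower have lower density at least $3/2048$.*

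The number of negative $d_i$ is always 1, 3 or 5. The conjecture holds in the first case by Mouhib's theorem, and Theorem 1 shows that it fails in both of the others.

The proof also applies to some real fields.

**Corollary 3.** *Infinitely many real quadratic fields of 2-rank 4 have a 2-class field tower of length at most 3. One of them is $\mathbb Q(\sqrt{14322\cdot167})$.*

We do not classify all finite towers of 2-rank 4. In particular, $\mathbb Q(\sqrt{-5460})$ satisfies neither (I) nor (II), and we do not decide that case.

### The method

We follow the strategy of Bush [Bu], which goes back to Boston and Leedham-Green [BL]. One approaches the unknown Galois group through its lower 2-central series. A finite amount of arithmetic data constrains each successive layer, until group theory alone shows that no infinite chain of admissible quotients exists. As Bush remarks, the conclusion then holds for every field with the same data.

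In rank 4, listing the possible quotients produces millions of groups [BW]. We treat them all at once by computing in the graded Lie algebra of the series. We also work with $\mathrm{Gal}(K^\infty/\mathbb Q)$, which is generated by involutions. The stopping rule is Proposition 5: a condition on a single layer forces complex conjugation to invert a whole open subgroup. That subgroup is then abelian, and so it is finite by class field theory.

The idea of reaching finiteness through an open abelian subgroup appears in [BW], where the existence of such a subgroup is conjectured for $\mathbb Q(\sqrt{-5460})$. The relations between inertia and Frobenius elements that we use are those of Fröhlich [Fr] and Koch [Ko]. The graded Lie algebra is Lazard's [La]; with its squaring operator, it was used by Labute and Mináč [LM] to study infinite pro-2 Galois groups.

## 2. A stopping rule for the lower 2-central series

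Let $\Gamma$ be a finitely generated pro-2 group. Subgroups are understood to be closed, and generation is topological. We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$, so that
$$[gh,k]=[g,k]^h\,[h,k].\tag{1}$$
If $x^2=1$, then $[g,x]^x=(g^x)^{-1}g$. Hence
$$[g,x]^x=[g,x]^{-1}\qquad\text{whenever }x^2=1.\tag{2}$$

The lower 2-central series is
$$P_1=\Gamma,\qquad P_{n+1}=P_n^2\,[P_n,\Gamma].$$
We use the following standard facts. The $P_n$ are open normal subgroups forming a basis of neighbourhoods of $1$, and $[P_m,P_n]\subseteq P_{m+n}$. Each $L_n=P_n/P_{n+1}$ is an $\mathbb F_2$-vector space, which we write additively. The commutator makes $L=\bigoplus_{n\ge1}L_n$ a graded Lie algebra over $\mathbb F_2$ (see [La]).

For $X\in L_1$ and $v\in L$ we abbreviate $[X,v]$ to $Xv$. The Jacobi identity then reads
$$[[X,Y],v]=X(Yv)+Y(Xv).$$

**Lemma 4.**

* **(a)** *For $n\ge2$, squaring induces a linear map $\pi:L_n\to L_{n+1}$, and $L_{n+1}=\pi L_n+[L_1,L_n]$.*
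* **(b)** *For $X\in L_1$ and $v\in L_n$ with $n\ge2$, we have $X(\pi v)=\pi(Xv)$.*
* **(c)** *If $X\in L_1$ is the class of an element $x$ with $x^2=1$, then $X(Xv)=\pi(Xv)$ for all $v\in L_n$ and all $n\ge1$.*
* **(d)** *If $L_{n+1}=\pi L_n$ for some $n\ge2$, then $L_{m+1}=\pi L_m$ for all $m\ge n$.*

*Proof.* (a) For $g,h\in P_n$ we have $(gh)^2\equiv g^2h^2$ modulo $[P_n,P_n]\subseteq P_{2n}\subseteq P_{n+2}$. So squaring gives a homomorphism $P_n\to L_{n+1}$, and it kills $P_{n+1}$. The formula for $L_{n+1}$ follows from the definition of $P_{n+1}$.

(b) For $g\in P_n$ and $x\in\Gamma$, equation (1) gives
$$[g^2,x]=[g,x]\,[[g,x],g]\,[g,x].$$
The middle factor lies in $P_{2n+1}\subseteq P_{n+3}$.

(c) By (2), $[[g,x],x]=[g,x]^{-2}$.

(d) If $L_{m+1}=\pi L_m$, then $[L_1,L_{m+1}]=\pi[L_1,L_m]\subseteq\pi L_{m+1}$ by (b). Now (a) gives $L_{m+2}=\pi L_{m+1}$. ∎

**Proposition 5.** *Let $c\in\Gamma$ satisfy $c^2=1$, and let $C\in L_1$ be its class. Suppose that for some $n\ge2$,*
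$$L_{n+1}=\pi L_n=CL_n.$$
*Then $y^c=y^{-1}$ for every $y\in P_{n+1}$. In particular, $P_{n+1}$ is abelian.*

*Proof.* We first show that $L_{m+1}=CL_m$ for all $m\ge n$. If this holds for $m$, then Lemma 4(b),(d) gives
$$L_{m+2}=\pi L_{m+1}=\pi CL_m=C\pi L_m=CL_{m+1}.$$

Fix $y\in P_{n+1}$. For each $m\ge n$ we construct $g_m\in\Gamma$ such that
$$y\equiv[g_m,c]\pmod{P_{m+1}}.$$
Take $g_n=1$. Given $g_m$, the equality $L_{m+1}=CL_m$ provides $h\in P_m$ with
$$[h,c]\equiv y\,[g_m,c]^{-1}\pmod{P_{m+2}}.$$
The subgroup $P_{m+1}/P_{m+2}$ is central in $\Gamma/P_{m+2}$. So by (1),
$$[hg_m,c]=[h,c]^{g_m}[g_m,c]\equiv[h,c]\,[g_m,c]\equiv y\pmod{P_{m+2}},$$
and we take $g_{m+1}=hg_m$.

By (2), conjugation by $c$ inverts each $[g_m,c]$. Therefore $y^c\equiv y^{-1}$ modulo every $P_{m+1}$, and so $y^c=y^{-1}$. A group on which inversion is an automorphism is abelian. ∎

## 3. Groups generated by five involutions

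Let $\ell$ be a $5\times5$ matrix over $\mathbb F_2$, and let $S\subseteq\{0,\dots,4\}$. We say that a pro-2 group $\Gamma$ has *type $(\ell,S)$* if the following hold.

* **(T1)** $\Gamma$ is generated by elements $x_0,\dots,x_4$ with $x_i^2=1$.
* **(T2)** Their classes $X_i\in L_1$ satisfy $\sum_j\ell_{ij}[X_i,X_j]=0$ in $L_2$, for each $i$.
* **(T3)** There is $c\in\Gamma$ with $c^2=1$ whose class in $L_1$ is $C=\sum_{i\in S}X_i$.

We do not assume that these conditions give a presentation of $\Gamma$. The arguments below use only spanning sets, and never linear independence.

**Theorem 6.** *Let $\Gamma$ have type $(M_{\rm I},\{0,1,2,3,4\})$, or type $(M_{\rm II}(\lambda,\mu),\{0,1,2\})$ with $(\lambda,\mu)\ne(0,0)$. Then $P_4$ is abelian and has index at most $2^{16}$ in $\Gamma$.*

Put $E_{ij}=E_{ji}=[X_i,X_j]$. By (T1), the abelianization of $\Gamma$ is elementary abelian. Hence $P_2=[\Gamma,\Gamma]$, and the $E_{ij}$ span $L_2$. Lemma 4(c) gives
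$$X_iE_{ij}=X_jE_{ij}=\pi E_{ij}.\tag{3}$$
We write $J(i,j,k)$ for the Jacobi identity
$$X_iE_{jk}+X_jE_{ik}+X_kE_{ij}=0.$$

In both cases we will find $\dim L_2\le5$ and $\dim L_3\le6$. Since $\dim L_1\le5$, this gives the bound on the index.

### Proof for $M_{\rm I}$

Read indices modulo 5. Condition (T2) says that $E_{i,i+1}=E_{i,i+2}$. Call this element $u_i$. Every pair of distinct indices has the form $\{i,i+1\}$ or $\{i,i+2\}$, so $u_0,\dots,u_4$ span $L_2$.

**Degree 3.** By (3),
$$X_iu_i=X_{i+1}u_i=X_{i+2}u_i=\pi u_i.\tag{4}$$
The identity $J(i,i+1,i+2)$ reads
$$X_iu_{i+1}+X_{i+1}u_i+X_{i+2}u_i=0.$$
The last two terms cancel by (4). So for all $i$,
$$X_iu_{i+1}=0,\qquad\text{equivalently}\qquad X_{i+4}u_i=0.\tag{5}$$
Since $E_{i+1,i+3}=u_{i+1}$ and $E_{i,i+3}=u_{i+3}$, the identity $J(i,i+1,i+3)$ reads
$$X_iu_{i+1}+X_{i+1}u_{i+3}+X_{i+3}u_i=0.$$
Put $z_i=X_{i+3}u_i$. By (5), the last equation says that $z_{i+3}=z_i$. Thus all the $z_i$ equal a single element $z$:
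$$X_{i+3}u_i=z\qquad\text{for all }i.\tag{6}$$
Equations (4), (5) and (6) determine every $X_ku_i$. By Lemma 4(a),
$$L_3=\pi L_2+\mathbb F_2z.$$

**Degree 4.** For each $k$ we have $z=X_ku_{k+2}$ by (6). Lemma 4(c) therefore gives $X_kz=\pi z$. Also $X_k\pi L_2\subseteq\pi L_3$ by Lemma 4(b). Hence $L_4=\pi L_3$, and this space is spanned by $\pi z$ and the $\pi^2u_i$.

Here $C=X_0+\dots+X_4$. Summing the formulas above gives $Cu_i=\pi u_i+z$ and $Cz=\pi z$. Consequently
$$\pi z=Cz,\qquad \pi^2u_i=C(\pi u_i+z).$$
So $L_4=\pi L_3=CL_3$. Proposition 5 with $n=3$ shows that $P_4$ is abelian. ∎

### Proof for $M_{\rm II}(\lambda,\mu)$

Put $\nu=\lambda\mu$. Then $(1+\mu)\nu=0$, and $\lambda+\mu+\nu=1$ because $(\lambda,\mu)\ne(0,0)$.

**Degree 2.** The five relations (T2) are
$$E_{04}=\lambda E_{01}+\mu E_{03},\qquad E_{01}+E_{12}+E_{13}+E_{14}=0,$$
$$E_{02}=E_{23},\qquad E_{13}+E_{23}+E_{34}=0,\qquad E_{14}=E_{34}.$$
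So $L_2$ is spanned by
$$a=E_{01},\quad b=E_{03},\quad r=E_{24},\quad s=E_{14}=E_{34},\quad w=E_{02}=E_{23},$$
and the remaining brackets are
$$E_{04}=\lambda a+\mu b,\qquad E_{13}=s+w,\qquad E_{12}=a+w.$$

**Degree 3.** By (3) and linearity:

* $X_0$ acts as $\pi$ on $a,b,w$;
* $X_1$ acts as $\pi$ on $a,s,w$;
* $X_2$ acts as $\pi$ on $a,r,w$;
* $X_3$ acts as $\pi$ on $b,s,w$;
* $X_4$ acts as $\pi$ on $r$, $s$ and $\lambda a+\mu b$.

Put $z=X_2s$. The Jacobi identities, used in the order shown, give
$$
\begin{aligned}
J(0,2,3):&\quad X_2b=0,\\
J(1,3,4):&\quad X_4w=\pi s,\\
J(0,2,4):&\quad X_0r=\pi(\lambda a+s),\\
J(1,2,3):&\quad X_3a=z+\pi w,\\
J(2,3,4):&\quad X_3r=z+\pi s,\\
J(0,1,3):&\quad X_1b=z+X_0s,\\
J(0,1,4):&\quad X_4a=(1+\mu)X_0s+\mu z+\lambda\pi a,\\
J(0,3,4):&\quad X_4b=X_0s+\lambda(z+\pi w)+\mu\pi b,\\
J(1,2,4):&\quad X_1r=z+X_4a+\pi s.
\end{aligned}
$$
Substitute the formulas for $X_4a$ and $X_4b$ into $X_4(\lambda a+\mu b)=\pi(\lambda a+\mu b)$. The result is $(\lambda+\mu+\nu)X_0s=\nu\pi w$, so $X_0s=\nu\pi w$. We now know all the products:

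| | $a$ | $b$ | $r$ | $s$ | $w$ |
|---|---|---|---|---|---|
| $X_0$ | $\pi a$ | $\pi b$ | $\pi(\lambda a+s)$ | $\nu\pi w$ | $\pi w$ |
| $X_1$ | $\pi a$ | $z+\nu\pi w$ | $(1+\mu)z+\pi(\lambda a+s)$ | $\pi s$ | $\pi w$ |
| $X_2$ | $\pi a$ | $0$ | $\pi r$ | $z$ | $\pi w$ |
| $X_3$ | $z+\pi w$ | $\pi b$ | $z+\pi s$ | $\pi s$ | $\pi w$ |
| $X_4$ | $\mu z+\lambda\pi a$ | $\lambda z+\mu\pi b+(\lambda+\nu)\pi w$ | $\pi r$ | $\pi s$ | $\pi s$ |

Put $t=z+\nu\pi w$. The table and Lemma 4(a) show that
$$L_3=\pi L_2+\mathbb F_2z=\pi L_2+\mathbb F_2t.$$
Here $C=X_0+X_1+X_2$. Adding the first three rows gives
$$Ca=\pi a,\quad Cb=\pi b+t,\quad Cr=\pi r+(1+\mu)t,\quad Cs=\pi s+t,\quad Cw=\pi w.$$
Thus
$$Cv\in\pi v+\mathbb F_2t\qquad\text{for all }v\in L_2.\tag{7}$$

**Degree 4.** For $i=1,2,3,4$, the table shows that $z\in X_iL_2+\pi L_2$. For $i=4$ this uses $(\lambda,\mu)\ne(0,0)$. By Lemma 4(b),(c), it follows that $X_iz\in\pi L_3$ for these $i$.

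Since $[X_0+X_3,X_2]=E_{02}+E_{23}=0$, the operators $X_0+X_3$ and $X_2$ commute. Hence
$$(X_0+X_3)z=X_2(X_0+X_3)s=X_2\,\pi(\nu w+s)\in\pi L_3.$$
So $X_0z\in\pi L_3$ as well, and $L_4=\pi L_3$. By Lemma 4(d),
$$L_{m+1}=\pi L_m\qquad\text{for all }m\ge3.\tag{8}$$

**Degree 5.** Lemma 4(c) gives $X_0(X_0r)=\pi(X_0r)$. By the table, this says that
$$\pi^2(\lambda a+\nu w)=\pi^2(\lambda a+s).$$
So $\pi^2(s+\nu w)=0$. Applying $X_2$ gives $\pi^2t=0$.

By (8) we now have $L_5=\pi^2L_3=\pi^3L_2$. By (7), $C\pi^2v=\pi^3v$ for every $v\in L_2$. Hence $L_5=\pi L_4=CL_4$. Proposition 5 with $n=4$ shows that $c$ inverts $P_5$, so $P_5$ is abelian.

**From $P_5$ to $P_4$.** Let $Z$ be the centralizer of $P_5$ in $\Gamma$, a closed normal subgroup. Every conjugate of $c$ inverts $P_5$. So $Z$ contains $[g,c]=c^gc$ for every $g\in\Gamma$. Let $I_m$ be the image of $Z\cap P_m$ in $L_m$. Then for $m\ge2$,
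$$CL_{m-1}\subseteq I_m,\qquad \pi I_m+[L_1,I_m]\subseteq I_{m+1}.$$

The space $I_2$ contains $CX_1=E_{01}+E_{12}=w$ and $CX_2=E_{02}+E_{12}=a$. So $I_3$ contains $\pi w$ and $z=X_3a+\pi w$, and hence $t$. By (7) it also contains $\pi L_2$. Thus $I_3=L_3$, and (8) gives $I_m=L_m$ for all $m\ge3$. Since $Z$ is closed, $P_3\subseteq Z$. In other words, $P_5$ is central in $P_3$.

In particular $[P_3,P_3]\subseteq P_6$ is central in $P_3$, so the commutator is bimultiplicative on $P_3$. For $g,h\in P_3$ we have $g^4\in P_5$, and therefore
$$[g^2,h^2]=[g^4,h]=1.$$
By (8), every element of $P_4$ is the product of the square of an element of $P_3$ and an element of $P_5$. Hence $P_4$ is abelian. ∎

## 4. Proof of Theorem 1

Genus theory shows that $K$ has 2-rank 4 and that
$$F=\mathbb Q(\sqrt{d_0},\dots,\sqrt{d_4})$$
is unramified over $K$. By maximality, $K^\infty$ is Galois over $\mathbb Q$. Put $\Gamma=\mathrm{Gal}(K^\infty/\mathbb Q)$. This is a pro-2 group.

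**Lemma 7.** *The group $\Gamma$ has type $(\ell,S)$, where $S=\{i:d_i<0\}$.*

*Proof.* For each $i$, choose a prime of $K^\infty$ above $p_i$. The extension $K^\infty/K$ is unramified, and $p_i$ has ramification index 2 in $K$. So the inertia group of the chosen prime has order 2, even when $p_i=2$. Let $x_i$ be its generator. The prime $p_i$ ramifies in $\mathbb Q(\sqrt{d_j})$ exactly when $j=i$. Hence $x_i$ negates $\sqrt{d_i}$ and fixes the other $\sqrt{d_j}$.

Let $F_1$ be the maximal elementary abelian subextension of $K^\infty/\mathbb Q$. The subfield of $F_1$ fixed by $x_0,\dots,x_4$ is unramified at every finite prime, so it equals $\mathbb Q$ by Minkowski's theorem. Thus the $x_i$ generate the Frattini quotient of $\Gamma$, and hence generate $\Gamma$. This proves (T1). It also shows that $[F_1:\mathbb Q]\le32$. So $F_1=F$ and $L_1=\mathrm{Gal}(F/\mathbb Q)$.

Let $y_i$ be a lift of Frobenius in the decomposition group of the chosen prime above $p_i$. It normalizes the inertia group $\{1,x_i\}$, so it commutes with $x_i$. For $j\ne i$, it multiplies $\sqrt{d_j}$ by $(d_j/p_i)=(-1)^{\ell_{ij}}$. Its class in $L_1$ is therefore
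$$\varepsilon_iX_i+\sum_j\ell_{ij}X_j$$
for some $\varepsilon_i\in\mathbb F_2$. Taking the class of $[x_i,y_i]=1$ in $L_2$ gives (T2).

Finally, let $c\in\Gamma$ be a complex conjugation. Then $c^2=1$, and $c$ negates $\sqrt{d_i}$ exactly when $d_i<0$. This gives (T3). ∎

Under either hypothesis (I) or (II), Lemma 7 and Theorem 6 show that $P_4$ is abelian and has index at most $2^{16}$ in $\Gamma$. Let $N$ be its fixed field. Then $N$ is a number field containing $K$, and $[N:K]\le2^{15}$.

The extension $K^\infty/N$ is abelian, pro-2 and everywhere unramified. So $K^\infty$ lies in the Hilbert 2-class field of $N$, which is finite over $N$. Therefore $K^\infty/K$ is finite. By the maximality of $K^\infty$, it equals that Hilbert 2-class field.

Let $G=\mathrm{Gal}(K^\infty/K)$. The length of the tower is the derived length of $G$. We have $G'\subseteq P_2$ and $G''\subseteq[P_2,P_2]\subseteq P_4$. Hence $G'''=1$. ∎

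## 5. Proofs of the corollaries

### Proof of Corollary 2

**(1)** The tables below list $d_j$ modulo $p_i$, or modulo 8 when $p_i=2$. An entry is bold exactly when $(d_j/p_i)=-1$.

The field $\mathbb Q(\sqrt{-14322})$ has discriminant $-57288=(-8)(-11)(-3)(-31)(-7)$.

| $p_i\backslash d_j$ | $-8$ | $-11$ | $-3$ | $-31$ | $-7$ |
|---|---|---|---|---|---|
| 2 | – | **5** | **5** | 1 | 1 |
| 11 | 3 | – | **8** | **2** | 4 |
| 3 | 1 | 1 | – | **2** | **2** |
| 31 | **23** | 20 | 28 | – | **24** |
| 7 | **6** | **3** | 4 | 4 | – |

So $\ell=M_{\rm I}$.

The field $\mathbb Q(\sqrt{-5565})$ has discriminant $-22260=(-4)(-3)(-7)\cdot5\cdot53$.

| $p_i\backslash d_j$ | $-4$ | $-3$ | $-7$ | $5$ | $53$ |
|---|---|---|---|---|---|
| 2 | – | **5** | 1 | **5** | **5** |
| 3 | **2** | – | **2** | **2** | **2** |
| 7 | **3** | 4 | – | **5** | 4 |
| 5 | 1 | **2** | **3** | – | **3** |
| 53 | 49 | **50** | 46 | **5** | – |

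So $\ell=M_{\rm II}(1,1)$.

**(2)** In either example, replace $p_4$ by any prime congruent to it modulo $8p_1p_2p_3$. By quadratic reciprocity, this changes neither the sign of $d_4$ nor the matrix $\ell$. Dirichlet's theorem provides infinitely many such primes. For instance, $\mathbb Q(\sqrt{-105q})$ has 2-rank 4 and a finite 2-class field tower for every prime $q\equiv53\pmod{840}$.

**(3)** We use Gerth's equidistribution theorem [Ge] in the following form. Order by $|D|$ the imaginary quadratic fields with exactly five ramified primes $q_1<\dots<q_5$. Those with even discriminant have density zero. For odd discriminants, record the residues $q_i\bmod4$, an odd number of which equal 3, and the ten symbols $(q_i/q_j)$ with $i<j$. Then each of the $2^4\cdot2^{10}$ possible patterns has density $2^{-14}$.

Suppose that all $q_i\equiv3\pmod4$. Draw an arrow $i\to j$ when $(-q_j/q_i)=-1$. By quadratic reciprocity, the $2^{10}$ patterns of symbols correspond bijectively to the tournaments on five labelled vertices. Condition (I) says that the tournament is isomorphic to the one on $\mathbb Z/5$ with arrows $i\to i+1$ and $i\to i+2$.

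In that tournament, $i+1$ is the unique out-neighbour of $i$ with an arrow to the other out-neighbour. So its automorphisms commute with $i\mapsto i+1$, and they are exactly the five translations. It therefore has $5!/5=24$ labellings. The fields satisfying (I) thus have density $24/2^{14}=3/2048$. ∎

### Proof of Corollary 3

Let $d_0,\dots,d_4$ satisfy (I). Choose a prime $q\equiv3\pmod4$ with $(-q/p_i)=1$ for $0\le i\le4$. There are infinitely many such primes by Dirichlet's theorem. Put $d_5=-q$ and
$$K_1=\mathbb Q(\sqrt{d_0d_1\cdots d_5}).$$
This field is real. By genus theory its ordinary class group has 2-rank 4.

Again by genus theory, the maximal elementary abelian subextension of $K_1^\infty/\mathbb Q$ is the maximal real subfield of $\mathbb Q(\sqrt{d_0},\dots,\sqrt{d_5})$. It is generated by the five numbers $\sqrt{d_jd_5}$ with $0\le j\le4$.

Let $\Gamma=\mathrm{Gal}(K_1^\infty/\mathbb Q)$. Choose inertia generators $x_0,\dots,x_5$ and Frobenius lifts $y_i$ as in Lemma 7.

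* For $i\le4$, the involution $x_i$ negates $\sqrt{d_id_5}$ and fixes the other four square roots. So $x_0,\dots,x_4$ generate $\Gamma$.
* For distinct $i,j\le4$, the element $y_i$ multiplies $\sqrt{d_jd_5}$ by $(d_jd_5/p_i)=(-1)^{\ell_{ij}}$. So (T2) holds with $\ell=M_{\rm I}$.
* The involution $x_5$ negates all five square roots. So (T3) holds with $c=x_5$ and $S=\{0,\dots,4\}$.

Thus $\Gamma$ has type $(M_{\rm I},\{0,\dots,4\})$, and the argument of Section 4 applies unchanged.

For the first example of Corollary 2 we may take $q=167$. Indeed, $-167$ is congruent to $1$ modulo $8\cdot3\cdot7$, to $3^2$ modulo $11$, and to $9^2$ modulo $31$. ∎
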